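\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\del{\partial}
\def\eps{\varepsilon}
\providecommand{\abs}[1]{\lvert #1\rvert}
\providecommand{\norm}[1]{\lVert #1\rVert}
\providecommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\divg}{div}

\title[Scattering at arbitrary energy]{Scattering at arbitrary energy for
critical nonlinear wave and Klein--Gordon equations in 2 space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The wave and Klein--Gordon equations with defocusing exponential nonlinearity
in the plane are shown to be globally well-posed in the whole energy space.
With a mass term, every solution scatters, even if the cubic term is kept.
Without mass and cubic terms, a solution scatters if its energy density has a
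finite first moment, and scattering holds for generic data of finite energy.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns real solutions of the Cauchy problem
\begin{equation}\label{eq:main}
 u_{tt}-\Delta u+mu+f(u)=0\ \text{ on }\RR\times\RR^2,\qquad
 (u,u_t)\vert_{t=0}=(u_0,u_1),
\end{equation}
where
\[
 f(u)=\mu u^3+g(u),\qquad g(u)=u(e^{u^2}-1-u^2),\qquad m,\mu\in\{0,1\}.
\]
With $F(u)=\int_0^uf$ and $V(u)=\frac m2u^2+F(u)$, the energy is
\[
 E=\int_{\RR^2}e\,dx,\qquad e=\tfrac12(u_t^2+\abs{\nabla u}^2)+V(u).
\]
The data of finite energy form the Banach space $X=Y\times L^2$, where
$Y=\{v\in L^p:\nabla v\in L^2\}$ and $p\in\{2,4,6\}$ is the order to which $V$
vanishes at $0$. Thus $Y=H^1$ if $m=1$.

The nonlinearity is critical in the sense of the Trudinger--Moser inequality.
For a bounded domain $\Omega$, the integral $\int_\Omega e^{\alpha v^2}$ is
finite for each $v\in H_0^1(\Omega)$, but it is bounded on
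$\{\norm{\nabla v}_2\le1\}$ only if $\alpha\le4\pi$. For this reason the size
of the data enters the theory. After the small data results of Nakamura and
Ozawa \cite{NO}, Ibrahim, Majdoub and Masmoudi \cite{IMM} proved global
well-posedness for $E\le2\pi$. With Nakanishi \cite{IMMN} they proved
scattering in the same range for $(m,\mu)=(1,0)$. Above $2\pi$ the problem is
locally well-posed in $H^1\times L^2$, but the flow is not uniformly continuous
\cite{IMM2}. Struwe \cite{St} showed that smooth solutions of
$u_{tt}-\Delta u+ue^{u^2}=0$, which is the case $m=\mu=1$, are nevertheless
global. For $m=\mu=0$, Sack \cite{Sa} proved scattering for smooth, compactly
supported, radial data of any size, and Sack and Struwe \cite{SS} removed the
symmetry assumption. To our knowledge, scattering above the threshold has not
been known for any larger class of data, nor in the presence of a mass.

We write $u[t]=(u(t),u_t(t))$ and
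\[
 \jap{u[t],\psi[t]}=\int(u_t\psi_t+\nabla u\cdot\nabla\psi+mu\psi)\,dx ,
\]
with associated norm $\norm{u[t]}$. A \emph{solution} on an interval $I$ is a
distributional solution with $u[\cdot]\in C(I;X)$. A \emph{free wave} is a
solution of $\psi_{tt}-\Delta\psi+m\psi=0$ of finite norm. For free waves the
scalar product does not depend on $t$, and we then omit $t$. We say that $u$
\emph{scatters} if $\norm{u[t]-v[t]}\to0$ as $t\to\infty$ for some free wave
$v$. The limit $t\to-\infty$ is covered by time reversal.

\begin{thm}\label{thm:gwp}
Let $m,\mu\in\{0,1\}$. For all $(u_0,u_1)\in X$ problem \eqref{eq:main} has a
unique solution on $\RR$. Its energy is conserved, and it depends continuously
on the data, locally uniformly in time.
\end{thm}

For the equation of \cite{Sa,SS} we dispense with smoothness and compact
support.

\begin{thm}\label{thm:wave}
Let $m=\mu=0$ and $(u_0,u_1)\in X$.
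\begin{enumerate}
\item[(i)] If $\int\abs x\,e(0,x)\,dx<\infty$, then $u$ scatters.
\item[(ii)] There is always a free wave $v_+$ such that
$\jap{u[t]-v_+[t],\psi[t]}\to0$ for every free wave $\psi$. The data for which
$u$ scatters contain a dense $G_\delta$ subset of $X$.
\end{enumerate}
\end{thm}

With a mass term no assumption on the data is needed.

\begin{thm}\label{thm:kg}
Let $m=1$ and $\mu\in\{0,1\}$. Every solution with data in $H^1\times L^2$
scatters to a free wave $v_+$ and satisfies
$\norm u_{L^4(\RR\times\RR^2)}\le C(E)$. The map $u[0]\mapsto v_+[0]$ is a
homeomorphism of $H^1\times L^2$ onto itself.
\end{thm}

In the remaining case $(m,\mu)=(0,1)$ no solution scatters to a non-zero free
wave, see Section \ref{sec:cubic}. We do not decide whether \emph{every}
solution of finite energy scatters when $m=\mu=0$. As far as we know this is
open even for the nonlinearity $u^5$, for which radial data with the weight
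$\abs x^{2/3}$ are treated in \cite{LSW}. The weight $\abs x$ in Theorem
\ref{thm:wave} is the one that is invariant under the scaling of the quintic
equation.

As in \cite{Sa}, we deduce scattering from a bound on the nonlinearity. The
following lemma is immediate from Duhamel's formula.

\begin{lemma}\label{lem:duhamel}
If $f(u)\in L^1([T,\infty);L^2)$ for some $T$, then $u$ scatters.
\end{lemma}

A function with small derivative in one direction satisfies an improved
Trudinger--Moser inequality. This mechanism is due to Struwe \cite{St}, and
Section \ref{sec:small} puts it in a local form. In Section \ref{sec:gwp} we
combine it with the dilation identity, following \cite{ShS,St}, to prove
Theorem \ref{thm:gwp}. In Section \ref{sec:wave} we prove Theorem
\ref{thm:wave}, with the conformal identity for truncated data in place of the
conformal inversion of \cite{Sa}.

Section \ref{sec:kg} contains the proof of Theorem \ref{thm:kg}. It uses
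Bourgain's induction on the energy \cite{Bo}, Nakanishi's Morawetz estimate
\cite{Na}, and the theorem of Killip, Stovall and Visan \cite{KSV} on the cubic
equation. The new point is that we never estimate the nonlinearity where the
solution concentrates. We only count the times at which this happens. A
concentration that is followed by a long quiet interval emits a free wave of
definite size, and the scalar product of $u$ with that wave survives all later
concentrations.

\section{Estimates for weakly concentrated functions}\label{sec:small}

\subsection{A concentration norm}
Fix a radial $\rho\in C_c^\infty(B_1)$ with $\rho\ge0$ and $\int\rho=1$. Set
$\rho_r=r^{-2}\rho(\cdot/r)$ and
\[
 \ell(r)=\Bigl(1+\log\frac1r\Bigr)^{1/2},\qquad
 \norm v_*=\sup_{0<r\le1}\frac{\norm{\rho_r*v}_\infty}{\ell(r)} .
\]

\begin{lemma}\label{lem:aniso}
Let $0<r\le\sigma\le1$, $B=B_{2\sigma}(x)$ and $\abs\omega=1$. Then
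\[
 \frac{\abs{\rho_r*v(x)}}{\ell(r)}\le
 C\Bigl(\norm{\nabla v}_{L^2(B)}+\frac{\norm v_{L^2(B)}}\sigma\Bigr)^{2/3}
 \Bigl(\norm{\del_\omega v}_{L^2(B)}+\frac{\norm v_{L^2(B)}}\sigma\Bigr)^{1/3}.
\]
\end{lemma}
\begin{proof}
Since $\ell(r/\sigma)\le\ell(r)$, we may scale to $\sigma=1$. After a cut-off
it suffices to bound the left side by
$C\norm v_{H^1}^{2/3}\norm{\del_\omega v}_2^{1/3}$ for $v\in H^1(\RR^2)$. For
$0<\theta\le1$ let $\Sigma=\{\abs{\xi\cdot\omega}\le\theta\jap\xi\}$. We have
$\abs{\Sigma\cap B_R}\le C\theta R^2$ for $R\ge1$, and therefore
\[
 \int_\Sigma\abs{\hat\rho(r\xi)}^2\jap\xi^{-2}\,d\xi\le C\theta\,\ell(r)^2 .
\]
For $\theta=1$ this says $\norm{\rho_r}_{H^{-1}}\le C\ell(r)$. Outside $\Sigma$
we have $\jap\xi\le\theta^{-1}\abs{\xi\cdot\omega}$. The Cauchy--Schwarz
inequality gives
\[
 \abs{\rho_r*v(x)}\le
 C\ell(r)\bigl(\theta^{1/2}\norm v_{H^1}+\theta^{-1}\norm{\del_\omega v}_2\bigr).
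\]
Choose $\theta=(\norm{\del_\omega v}_2/\norm v_{H^1})^{2/3}$.
\end{proof}

In particular $\norm v_*\le C\norm v_Y$. The space $C_c^\infty$ is dense in
$Y$. Hence, for $v\in Y$, the quotient $\rho_r*v(x)/\ell(r)$ tends to zero
uniformly as $r\to0$ or $\abs x\to\infty$, and the supremum defining
$\norm v_*$ is attained at some $(r,x)$.

\subsection{The nonlinear term}
Recall that $Y\subset L^q$ for $p\le q<\infty$. For $A\ge1$ let $\mathcal U_A$
be the set of all $u\in Y$ with $\norm u_Y\le A$ that can be written as
\[
 u=b+w,\qquad\norm b_\infty\le A,\quad\norm{\nabla w}_2\le A,\quad
 \norm w_*\le\tfrac1{10}.
\]
By density, each point of $Y$ has a neighbourhood that lies in some
$\mathcal U_A$. The same then holds for each compact subset of $Y$.

\begin{lemma}\label{lem:exp}
For $u,v\in\mathcal U_A$ we have
\[
 \int u^6e^{5u^2}dx+\norm{f(u)}_4\le C(A),\qquad
 \norm{f(u)-f(v)}_2\le C(A)\norm{u-v}_6 .
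\]
Moreover $\int\abs u^7e^{4u^2}dx\to0$ as $\norm u_*\to0$, uniformly for
$\norm u_Y\le A$.
\end{lemma}
\begin{proof}
Let $\norm w_*\le\eta$ and $\lambda\ge2\eta$, and define $r$ by
$\eta\ell(r)=\lambda/2$. Then $\abs{\rho_r*w}\le\lambda/2$ and
$\norm{w-\rho_r*w}_2\le r\norm{\nabla w}_2$, so that
\begin{equation}\label{eq:distr}
 \abs{\{\abs w>\lambda\}}\le C\lambda^{-2}
 \exp\Bigl(-\frac{\lambda^2}{2\eta^2}\Bigr)\norm{\nabla w}_2^2 .
\end{equation}
With $\eta=\frac1{10}$ we get $\abs{\{\abs u>\lambda\}}\le C(A)e^{-12\lambda^2}$
for $\lambda\ge2A$. Together with $\norm u_6\le C(A)$ this bounds
$\int u^6e^{5u^2}$. The next two claims follow from
\[
 \abs{f(u)}^4+\abs{f'(u)}^3\le Cu^6e^{5u^2},\qquad
 \abs{f(u)-f(v)}\le(f'(u)+f'(v))\abs{u-v}.
\]
The last claim follows by dominated convergence from \eqref{eq:distr} with
$w=u$ and from $\abs{\{\abs u>\lambda\}}\le C(A)\lambda^{-6}$.
\end{proof}

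\subsection{Local solutions and energy identities}
By Lemma \ref{lem:exp} the map $f:Y\to L^2$ is locally Lipschitz, and $E$ is
continuous on $X$. The linear flow is a strongly continuous group on $X$,
because a free wave satisfies $\norm{\psi(t)-\psi(0)}_2\le\abs t\norm\psi$. The
contraction principle gives local existence, uniqueness and continuous
dependence in $X$ (for $m=1$ see also \cite{IMM2}), and finite speed of
propagation holds as usual. If $u(t)$ remains in a fixed set $\mathcal U_A$ on
a bounded interval, then $f(u)$ is bounded in $L^2$. In that case $u[t]$
converges at the end points and the solution can be continued.

Since $f(u)\in C(I;L^2)$, all multiplier identities below are justified by
mollifying in $x$. With $P=u_t\nabla u$ and
$L=\frac12(u_t^2-\abs{\nabla u}^2)-V(u)$ we have
\begin{equation}\label{eq:cons}
 \del_te=\divg P,\qquad\del_tP=\divg(\nabla u\otimes\nabla u)+\nabla L .
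\end{equation}
Thus $E$ is conserved, and
\begin{equation}\label{eq:cone}
 \int_{B_R(x)}e(t)\le\int_{B_{R+\abs{t-t'}}(x)}e(t'),\qquad
 \int_{\abs x>R+\abs t}e(t)\le\int_{\abs x>R}e(0).
\end{equation}
For a unit vector $\nu$ put
\[
 e_\nu=e+\nu\cdot P=\tfrac12\abs{\nabla u+\nu u_t}^2+V(u).
\]
If $\nu$ is constant, then \eqref{eq:cone} also holds for $e_\nu$. Indeed, let
$a=u_t+\del_\nu u$ and $b=\del_{\nu^\perp}u$, so that
$e_\nu=\frac12a^2+\frac12b^2+V$. By \eqref{eq:cons}, $\del_te_\nu=\divg j$,
where $j$ has the components $\frac12a^2-\frac12b^2-V$ and $ab$ in the frame
$(\nu,\nu^\perp)$. Hence $\abs j\le e_\nu$.

Finally, for every free wave $\psi$,
\begin{equation}\label{eq:localpair}
 \del_t(u_t\psi_t+\nabla u\cdot\nabla\psi+mu\psi)
 =\divg(u_t\nabla\psi+\psi_t\nabla u)-f(u)\psi_t ,
\end{equation}
and consequently
\begin{equation}\label{eq:pair}
 \frac d{dt}\jap{u[t],\psi[t]}=-\int f(u)\psi_t\,dx .
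\end{equation}

\section{Global existence for large data}\label{sec:gwp}
After a reflection and a translation of time, it suffices to show that a
solution on $(0,T]$ can be continued beyond $t=0$. As $u_t$ is bounded in $L^2$
and $u$ is bounded in $Y$, there is $u^*\in Y$ such that
\[
 w(t):=u(t)-u^*=\int_0^tu_t\,dt',\qquad\norm{w(t)}_2\le Ct .
\]
We will prove that
\begin{equation}\label{eq:wsmall}
 \norm{w(t)}_*\to0\quad\text{as }t\to0 .
\end{equation}
Then $u(t)$ stays in some $\mathcal U_A$, and Theorem \ref{thm:gwp} follows.

\subsection{Energy outside the cone}
The origin of $\RR^2$ may be placed at any point.

\begin{lemma}\label{lem:out}
We have $\int_{t<\abs x<R}(e+t^{-2}w^2)\,dx\to0$ as $(t,R)\to(0,0)$.
\end{lemma}
\begin{proof}
By \eqref{eq:cone}, $\int_{B_t}e(t)$ decreases to a limit $E_*$ as $t\to0$.
Given $\eps>0$, choose $t_0$ and then $R>0$ with
$\int_{B_{t_0+R}}e(t_0)<E_*+\eps$. For $t\le t_0$ we have
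$\int_{B_R}e(t)<E_*+\eps$, and so $\int_{t<\abs x<R}e(t)<\eps$. Integrating
$u_t$ in time gives $\int_{t<\abs x<R}w^2\le2\eps t^2$.
\end{proof}

\subsection{Energy inside the cone}
\begin{lemma}\label{lem:in}
We have $\int_{B_t}\bigl(\abs{\nabla u+\frac xtu_t}^2+t^{-2}w^2\bigr)dx\to0$ as
$t\to0$.
\end{lemma}
\begin{proof}
Let $h=te+x\cdot P+\frac12wu_t$. From \eqref{eq:cons} and the equation,
\[
 \del_th=\divg J+3V(u)-\tfrac12wV'(u)+\tfrac12\nabla u^*\cdot\nabla u ,
\]
where $J=tP+(x\cdot\nabla u)\nabla u+Lx+\frac12w\nabla u$. On $B_{2t}$ we have
$\abs h+\abs J\le Ct(e+t^{-2}w^2)$. If $\abs u\ge2\abs{u^*}$, then
\[
 3V(u)-\tfrac12wV'(u)\le3V(u)-\tfrac14uV'(u)\le C .
\]
Otherwise the left side is at most $4u^*V'(2u^*)$, which is a fixed locally
integrable function.

Take $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$, and
set
\[
 H(t)=\int\chi(x/t)h\,dx,\qquad Z(t)=\int\chi(x/t)w^2\,dx .
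\]
Both tend to $0$ as $t\to0$. Lemma \ref{lem:out} controls all terms in which
$\chi$ is differentiated. So $H'\le o(1)$, and hence $H\le o(t)$. The same
lemma shows that $Z'=2\int\chi(x/t)wu_t\,dx+o(t)$ and that
\[
 \int_{B_t}(te+x\cdot P)\,dx+\tfrac12\int\chi(x/t)wu_t\,dx=H+o(t)\le o(t).
\]
On $B_t$ we have $te+x\cdot P\ge\frac t2\abs{\nabla u+\frac xtu_t}^2\ge0$.
Therefore $Z'\le o(t)$ and $Z=o(t^2)$. It follows that
$\int\chi(x/t)wu_t\,dx=o(t)$, and the last display gives the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gwp}}
Suppose that \eqref{eq:wsmall} fails. Then
$\abs{\rho_{r_n}*w(t_n,x_n)}\ge\eps\ell(r_n)$ for some $\eps>0$, $r_n\le1$ and
$t_n\to0$. By \eqref{eq:cone} the energy outside a large ball is small,
uniformly on $(0,T]$. So Lemma \ref{lem:aniso} with $\sigma=1$ shows that $x_n$
is bounded, and we may assume $x_n\to0$. From $\abs{\rho_r*w(t)}\le Ct/r$ we
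get first $r_n\to0$ and then $r_n/t_n\to0$.

Fix $\delta\in(0,1)$. We apply Lemma \ref{lem:aniso} to $w(t_n)$ at $x_n$, with
$\sigma=\delta t_n$ and $\omega\perp x_n$. On the ball $B=B_{2\sigma}(x_n)$,
\[
 \abs{\del_\omega w}\le\Bigl\lvert\nabla u+\frac x{t_n}u_t\Bigr\rvert
 +2\delta\abs{u_t}+\abs{\nabla u^*}.
\]
We use this on $B\cap B_{t_n}$ together with Lemma \ref{lem:in}, and we use
Lemma \ref{lem:out} on $B\setminus B_{t_n}$. The result is
$\sigma^{-1}\norm w_{L^2(B)}\to0$ and
$\limsup\norm{\del_\omega w}_{L^2(B)}\le C\delta$. Hence
$\eps\le C\delta^{1/3}$ with $C$ independent of $\delta$, which is false for
small $\delta$. \qed

\section{Scattering for the massless equation}\label{sec:wave}
In this section $m=0$. Except in Section \ref{sec:cubic}, also $\mu=0$.

\subsection{Decay of the potential energy}
Assume that $\int\abs xe(0,x)\,dx<\infty$. Hardy's inequality on rays gives
$\int\abs x^{-1}u_0^2\le4\int\abs x\abs{\nabla u_0}^2$. Hence the function
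\[
 \beta(t)=\int\min\{1,\abs x^2/t^2\}\,e(0,x)\,dx
 +t^{-2}\int_{4t<\abs x<5t}u_0^2\,dx
\]
is integrable on $(0,\infty)$ and tends to $0$ as $t\to\infty$.

\begin{lemma}\label{lem:decay}
For $t>0$ we have
\[
 \int F(u)\,dx+\int_{B_{3t}}\Bigl\lvert\nabla u+\frac xtu_t\Bigr\rvert^2dx
 +\int_{\abs x>2t}e\,dx\le C\beta(t).
\]
\end{lemma}
\begin{proof}
For a solution with compactly supported data consider the conformal energy
\cite{Str},
\[
 Q=\int\bigl((t^2+\abs x^2)e+2t\,x\cdot P+tuu_t-\tfrac12u^2\bigr)dx .
\]
By \eqref{eq:cons}, $Q'=t\int(6F(u)-uf(u))\,dx\le0$ for $t\ge0$. An integration
by parts gives
\begin{align*}
 Q&=\tfrac12\int\bigl((tu_t+x\cdot\nabla u+u)^2+\abs{t\nabla u+xu_t}^2
 +(x^\perp\cdot\nabla u)^2\bigr)dx\\
 &\quad+\int(t^2+\abs x^2)F(u)\,dx .
\end{align*}
Now fix $t$. Apply this to the solution with data $\chi(x/t)(u_0,u_1)$, where
$\chi\in C_c^\infty(B_5)$, $0\le\chi\le1$ and $\chi=1$ on $B_4$. That solution
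has $Q(0)\le Ct^2\beta(t)$, and at time $t$ it agrees with $u$ on $B_{3t}$. The
region $\abs x>2t$ is covered by \eqref{eq:cone}.
\end{proof}

Since $u^6\le12F(u)$, we obtain $u\in L^6([0,\infty)\times\RR^2)$ and
$\norm{u(t)}_6\to0$. Let $t\ge4$, $x_0\in\RR^2$ and $\omega\perp x_0$. The ball
$B_2(x_0)$ lies in $B_{3t}$ or in $\{\abs x>2t\}$. In both cases
\[
 \norm{\del_\omega u(t)}_{L^2(B_2(x_0))}\le C\beta(t)^{1/2}+CE^{1/2}t^{-1}.
\]
Lemma \ref{lem:aniso} now gives $\norm{u(t)}_*\to0$. So $u([0,\infty))$ lies in
some $\mathcal U_A$, and
\begin{equation}\label{eq:f4}
 \sup_{t\ge0}\norm{f(u(t))}_4<\infty .
\end{equation}

\subsection{Proof of Theorem \ref{thm:wave}\,(i)}
Let $\Pi_N$ be the Littlewood--Paley projection to the dyadic frequency $N$. If
$v_{tt}-\Delta v=h_1+h_2+h_3$ on an interval containing $t_0$, the Strichartz
estimates \cite[Theorem 1.2]{KT} and scaling give
\begin{equation}\label{eq:strwave}
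\begin{split}
 \norm{\Pi_Nv}_{L^4_tL^\infty_x}
 &\le CN^{-1/4}\bigl(\norm{\Pi_Nv[t_0]}+\norm{h_1}_{L^1_tL^2_x}\bigr)\\
 &\quad+CN^{1/4}\norm{h_2}_{L^{6/5}_{t,x}}+CN^{1/2}\norm{h_3}_{L^{4/3}_tL^1_x}.
\end{split}
\end{equation}
Write $f(u)=f_1+f_2$ with $f_2=f(u)\mathbf 1_{\{\abs u>1\}}$. Then
$\abs{f_1}\le C\abs u^5$. By \eqref{eq:f4}, H\"older's inequality and
$\abs{\{\abs u>1\}}\le\norm u_6^6$,
\[
 \norm{f_2}_1\le C\norm u_6^{9/2},\qquad
 \norm{f_2}_2\le C\norm u_6^{3/2}\norm u_\infty^3 .
\]
In the second bound we used that $f_2=0$ unless $\norm u_\infty>1$. Thus
$f_1\in L^{6/5}_{t,x}$ and $f_2\in L^{4/3}_tL^1_x$ on $[0,\infty)$. By the dual
form of Hardy's inequality, $L^2(\abs x\,dx)\subset\dot H^{-1/2}$, so
$\norm{\Pi_Nu[0]}\le CN^{1/2}$. Summing \eqref{eq:strwave} over $N\le1$ shows
that the low frequency part of $u$ belongs to $L^4([0,\infty);L^\infty)$.

Now put $\eps=\norm u_{L^6([T,\infty)\times\RR^2)}$ and
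$Z(T')=\norm u_{L^4([T,T'];L^\infty)}$. We sum \eqref{eq:strwave} over $N>1$,
with $t_0=T$ and $h_1=-f(u)$. This shows that $Z$ is finite, hence continuous,
and that
\[
 Z\le C+C\norm{f(u)}_{L^1([T,T'];L^2)},\qquad
 \norm{f(u)}_{L^1([T,T'];L^2)}\le C(\eps^3Z^2+\eps^{3/2}Z^3),
\]
with $C$ independent of $T$ and $T'$. For large $T$ the number $\eps$ is so
small that $Z$ stays bounded, by continuity. Lemma \ref{lem:duhamel} completes
the proof. \qed

\subsection{The case of arbitrary finite energy}
Let $s=t-\abs x$ and $\nu=x/\abs x$. Differentiating $\int e\arctan s\,dx$ in
time gives the flux bound
\begin{equation}\label{eq:flux}
 \int_0^\infty\!\!\int\jap s^{-2}e_\nu\,dx\,dt\le\pi E .
\end{equation}

\begin{lemma}\label{lem:tail}
For every solution and every $T\ge8$,
\[
 \int_T^\infty\!\!\int t^{-1/2}\jap s^{-4}\abs{f(u)}\,dx\,dt\le C(E)T^{-1/12}.
\]
\end{lemma}
\begin{proof}
We have $\abs{f(u)}\le C(\abs u^5+\abs uF(u))$ and $\int\jap s^{-4}dx\le Ct$.
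By H\"older's inequality and \eqref{eq:flux}, the region $\abs u\le t^{1/3}$
contributes at most $C(E)T^{-1/6}$.

Let $\varphi=t^{-3/4}\jap s^{-4}$ and
$\gamma(u)=(\abs u-1)_+\operatorname{sgn}u$. Multiply the equation by
$\varphi\gamma(u)$ and integrate over $1\le t\le T'$:
\begin{align*}
 \iint\varphi\gamma(u)f(u)&=-\Bigl[\int\varphi\gamma(u)u_t\Bigr]_1^{T'}
 +\iint_{\abs u>1}\varphi(u_t^2-\abs{\nabla u}^2)\\
 &\quad+\iint\gamma(u)(\varphi_tu_t-\nabla\varphi\cdot\nabla u).
\end{align*}
Here $\gamma(u)^2\le Ce_\nu$, $\abs{u_t^2-\abs{\nabla u}^2}\le C(e\,e_\nu)^{1/2}$
and $\abs{\nabla_{t,x}\varphi}\le C\varphi$. By the Cauchy--Schwarz inequality
and \eqref{eq:flux}, the right side is at most
$CE+C\iint\varphi\,(e\,e_\nu)^{1/2}\le CE$. In the region $\abs u>t^{1/3}\ge2$
we have $t^{-1/2}\jap s^{-4}\abs{f(u)}\le2t^{-1/12}\varphi\gamma(u)f(u)$. The
claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wave}\,(ii)]
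Let $\mathcal D$ be the dense set of free waves whose data have Fourier
transforms in $C_c^\infty(\RR^2\setminus\{0\})$. By stationary phase, all
derivatives of $\psi\in\mathcal D$ are $O(t^{-1/2}\jap s^{-4})$. By
\eqref{eq:pair} and Lemma \ref{lem:tail}, $\jap{u[t],\psi[t]}$ converges as
$t\to\infty$, uniformly for data of bounded energy. Since $\norm{u[t]}$ is
bounded, the limits define a free wave $v_+$ with the stated property.

For $\psi\in\mathcal D$, the number $\jap{v_+,\psi}$ is a locally uniform limit
of continuous functions of $u[0]\in X$. So $\norm{v_+}$ is lower semicontinuous
on $X$, and
\[
 d:=E-\tfrac12\norm{v_+}^2
 =\lim_{t\to\infty}\Bigl(\tfrac12\norm{u[t]-v_+[t]}^2+\int F(u(t))\,dx\Bigr)\ge0
\]
is upper semicontinuous. Thus $\{d=0\}=\bigcap_k\{d<1/k\}$ is a $G_\delta$ set
on which scattering holds. It contains $C_c^\infty\times C_c^\infty$, by part
(i) and Lemma \ref{lem:decay}.
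\end{proof}

\subsection{The role of the cubic term}\label{sec:cubic}
The following argument is in the spirit of Glassey \cite{Gl}. Let
$(m,\mu)=(0,1)$, and suppose that $u$ scatters to $v\ne0$. Choose
$\psi\in\mathcal D$ with $\jap{v,\psi}\ne0$. By the Riemann--Lebesgue lemma,
$\int\nabla v\cdot\nabla\psi\,dx\to\frac12\jap{v,\psi}$. So for large $t$,
\[
 0<c\le\Bigl\lvert\int u\,\Delta\psi\,dx\Bigr\rvert
 \le C\Bigl(t\int\jap s^{-2}u^4\,dx\Bigr)^{1/4}.
\]
This contradicts \eqref{eq:flux}, which also holds for $\mu=1$, with
$e_\nu\ge u^4/4$.

\section{Scattering for the massive equation}\label{sec:kg}
Now let $m=1$ and fix $E_0>0$. All solutions in this section have energy at
most $E_0$, and all constants may depend on $E_0$.

\subsection{Quiet intervals}
Let $S(I)=L^{12/5}(I;L^{12})$. For $t_0\in I$, the Strichartz estimate (see
\cite[Section 2]{KSV}) reads
\begin{equation}\label{eq:strkg}
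 \norm v_{S(I)}+\sup_I\norm{v[t]}\le
 C\bigl(\norm{v[t_0]}+\norm{v_{tt}-\Delta v+v}_{L^1(I;L^2)}\bigr).
\end{equation}
The left side controls the norms of $L^3_tL^6_x$ and $L^4_{t,x}$, because
\[
 \norm v_6^3\le\norm v_{12}^{12/5}\norm v_2^{3/5},\qquad
 \norm v_4^4\le\norm v_{12}^{12/5}\norm v_2^{8/5}.
\]
We use the following theorem of Killip, Stovall and Visan \cite{KSV}, which
rests on Dodson's work \cite{Do}: \emph{every real solution of
$U_{tt}-\Delta U+U+U^3=0$ with data in $H^1\times L^2$ of energy at most $E_0$
is global and satisfies $\norm U_{L^4(\RR\times\RR^2)}\le C(E_0)$.} We have
$\norm{U^3}_{L^1L^2}\le\norm U_{L^4}^{3/2}\norm U_S^{3/2}$. Applying
\eqref{eq:strkg} on intervals where the $L^4$ norm is small, we find
$\norm U_{S(\RR)}\le\Lambda=\Lambda(E_0)$. We take $\Lambda$ so large that this
bound also holds for free waves of energy at most $E_0$.

\begin{lemma}\label{lem:quiet}
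There is $\eta\in(0,\frac1{10}]$ with the following property. If
$\norm{u(t)}_*\le\eta$ for all $t$ in an interval $I$, then for $0<\delta\le1$,
\begin{gather*}
 \norm u_{S(I)}+\norm{f(u)}_{L^1(I;L^2)}+\norm{f(u)}_{L^{4/3}(I\times\RR^2)}
 \le C,\\
 \norm{f(u)-\rho_\delta*f(u)}_{L^1(I;L^2)}\le C\delta^{1/10}.
\end{gather*}
\end{lemma}
\begin{proof}
By H\"older's inequality and Lemma \ref{lem:exp}, for $t\in I$,
\[
 \norm{g(u)}_2\le\norm u_{12}^{12/5}
 \bigl\lVert\abs u^{13/5}e^{u^2}\bigr\rVert_{10/3}
 \le\eps(\eta)\norm u_{12}^{12/5},
\]
where $\eps(\eta)\to0$ as $\eta\to0$. Fix $t_0\in I$ and let $U$ solve
$U_{tt}-\Delta U+U+\mu U^3=0$ with $U[t_0]=u[t_0]$. Then
\[
 \norm{u^3-U^3}_{L^1L^2}\le
 C\bigl(\norm U_{L^3L^6}+\norm{u-U}_{L^3L^6}\bigr)^2\norm{u-U}_{L^3L^6}.
\]
Divide $\RR$ into boundedly many intervals on which $\norm U_{L^3L^6}$ is
small, and apply \eqref{eq:strkg} to $u-U$ on each of them in turn. This yields
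$\eps_1=\eps_1(E_0)>0$ such that, for every interval $J\ni t_0$, the bound
$\norm{g(u)}_{L^1(J;L^2)}\le\eps_1$ implies $\norm u_{S(J)}\le\Lambda+1$. Choose
$\eta$ with $\eps(\eta)(\Lambda+1)^{12/5}\le\eps_1/2$. Continuity in $J$ then
gives $\norm u_{S(I)}\le\Lambda+1$, and with it the $L^1L^2$ bound.

Since $\norm{f(u)}_4+\norm u_{12}\le C$, we also have
\[
 \norm{f(u)}_{4/3}^{4/3}\le C\norm u_4^4+C\abs{\{\abs u>1\}}^{2/3}
 \le C\norm u_{12}^{12/5}.
\]
Finally, let $u_h=u(\cdot+h)$ with $\abs h\le\delta$, and put
$z=\max\{\abs u,\abs{u_h}\}$. Then $\norm{u_h-u}_2\le C\delta$. From
$g'(u)\le3u^4e^{u^2}$ and H\"older's inequality,
\begin{align*}
 \norm{g(u_h)-g(u)}_2&\le C\norm{u_h-u}_2^{1/10}\norm z_{12}^{12/5}
 \norm{z^{5/2}e^{z^2}}_4\le C\delta^{1/10}\norm u_{12}^{12/5},\\
 \norm{u_h^3-u^3}_2&\le C\norm z_{12}^2\norm{u_h-u}_3
 \le C\delta^{3/5}\norm u_{12}^{12/5}.
\end{align*}
Integration in $t$ and averaging in $h$ complete the proof.
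\end{proof}

We fix this $\eta$ and call such intervals \emph{quiet}. We call $(t,x)$ a
\emph{concentration point}, and $t$ a \emph{concentration time}, if
$\abs{\rho_r*u(t,x)}\ge\eta\ell(r)$ for some $r\in(0,1]$. The concentration
times form the closed set $\{t:\norm{u(t)}_*\ge\eta\}$. Times are
\emph{separated} if their mutual distances are at least $1$.

Suppose an interval contains at most $K$ separated concentration times. Then it
is the union of at most $K$ intervals of length at most $1$, which we call
\emph{short}, and at most $K+1$ quiet intervals, all with disjoint interiors.

\subsection{Existence of long quiet intervals}
\begin{lemma}\label{lem:virial}
Let $(t_0,x_0)$ be a concentration point, let
$Q=[t_0-1,t_0]\times B_4(x_0)$, and let $\alpha\in\RR^2$ with $\abs\alpha\le4$.
Then
\[
 \iint_Q\bigl(\abs{\nabla u+\alpha u_t}^2+uf(u)\bigr)dx\,dt\ge c>0 .
\]
\end{lemma}
\begin{proof}
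Denote the integral by $\eps$ and assume $\eps\le1$. As $u^6\le2uf(u)$, we have
$\iint_Q(u^2+V(u))\le C\eps^{1/3}$. Take a smooth $\varphi\ge0$, supported in
the interior of $Q$ and equal to $1$ on
$[t_0-\frac23,t_0-\frac13]\times B_3(x_0)$. Testing the equation with
$\varphi u$ gives
\[
 \iint\varphi(u_t^2-\abs{\nabla u}^2)
 =\iint\bigl(\varphi uV'(u)+\tfrac12u^2(\varphi_{tt}-\Delta\varphi)\bigr)
 =O(\eps^{1/3}).
\]
Also $\iint\varphi(\abs{\nabla u}^2-\abs\alpha^2u_t^2)=O(\eps^{1/2})$. Adding,
we get $(1-\abs\alpha^2)\iint\varphi u_t^2=O(\eps^{1/3})$.

Write $\alpha=\abs\alpha\nu$ with $\abs\nu=1$. Since
$\abs{\nu-\alpha}^2\le\bigl\lvert1-\abs\alpha^2\bigr\rvert$, it follows that
$\iint\varphi e_\nu\le C\eps^{1/3}$. So $\int_{B_3(x_0)}e_\nu\le C\eps^{1/3}$ at
some time in $[t_0-1,t_0]$. By \eqref{eq:cone} for $e_\nu$, at time $t_0$,
\[
 \int_{B_2(x_0)}\bigl(\abs{\del_{\nu^\perp}u}^2+u^2\bigr)dx
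 \le2\int_{B_2(x_0)}e_\nu\,dx\le C\eps^{1/3}.
\]
Lemma \ref{lem:aniso} now gives $\eta\le C\eps^{1/18}$.
\end{proof}

We recall Nakanishi's Morawetz estimate \cite{Na}, which in our setting reads
\begin{equation}\label{eq:mor}
 \int_1^\infty\!\!\int
 \frac{\abs{t\nabla u+xu_t}^2+t^2uf(u)}{(t^2+\abs x^2)^{3/2}}\,dx\,dt\le CE .
\end{equation}
To verify it, raise indices with $\operatorname{diag}(-1,1,1)$. Put
$a=(t^2+\abs x^2)^{1/2}$ and $q=\frac12\del^i\del_ia=t^2/a^3$, and let $T_{ij}$
be the stress-energy tensor, which is divergence free by \eqref{eq:cons}. Then
\begin{multline*}
 \del^i\bigl(T_{ij}\del^ja+qu\,\del_iu-\tfrac12u^2\del_iq\bigr)\\
 =\frac{\abs{t\nabla u+xu_t}^2+(x^\perp\cdot\nabla u)^2}{a^3}
 +q\,(uf(u)-2F(u))-\tfrac12u^2\del^i\del_iq .
\end{multline*}
For $t\ge1$ the current on the left is $O(e)$ and $\del^i\del_iq=O(t^{-3})$.
Moreover $uf-2F\ge\frac12uf$. Integration gives \eqref{eq:mor}. The covering
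argument in the next proof is also modelled on \cite{Na}.

\begin{lemma}\label{lem:gap}
If $s_1<\dots<s_K$ are separated concentration times and $K\ge2$, then
$\max_k(s_{k+1}-s_k)\ge c\log K$.
\end{lemma}
\begin{proof}
Translate time so that $s_1=2$, and choose concentration points $(s_k,x_k)$. By
Lemma \ref{lem:aniso} and \eqref{eq:cone}, each ball $B_{2s_k}(x_k)$ carries
energy at least $c$ at time $0$. Go through these balls in order, and keep a
ball if it is disjoint from those kept before. At most $C$ balls are kept, and
each $x_k$ satisfies $\abs{x_k-y}\le4s_k$ for the centre $y$ of one of them.

Put $\alpha_k=(x_k-y)/s_k$. On $Q_k=[s_k-1,s_k]\times B_4(x_k)$ we have
$\abs{(x-y)/t-\alpha_k}\le C/s_k$. Let $\mathcal M_y$ be the integrand of
\eqref{eq:mor} with the origin moved to $y$. Lemma \ref{lem:virial} gives
\[
 s_k^{-1}\le C\iint_{Q_k}\mathcal M_y+Cs_k^{-3}.
\]
The sets $Q_k$ do not overlap, and only boundedly many $y$ occur. Hence
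$\sum_ks_k^{-1}\le C$. If all gaps are at most $D$, then $s_k\le2kD$, and so
$\log K\le CD$.
\end{proof}

\subsection{Crossing a concentration time}
On a short interval we have no bound for $f(u)$ in $L^1L^2$ in terms of $E_0$.
The next lemma replaces such a bound. Set
\[
 \norm{\psi[t]}_{\rm loc}^2=\sup_y\int_{B_1(y)}
 (\psi_t^2+\abs{\nabla\psi}^2+\psi^2)\,dx .
\]

\begin{lemma}\label{lem:cross}
For every solution $u$, free wave $\psi$ and interval $J$ with $\abs J\le1$,
\[
 \Bigl\lvert\int_J\int f(u)\psi_t\,dx\,dt\Bigr\rvert
 \le C\sup_{t\in J}\norm{\psi[t]}_{\rm loc}.
\]
\end{lemma}
\begin{proof}
Call the supremum $\Psi$. Let $(\chi_k)_{k\in\mathbb Z^2}$ be a smooth
partition of unity, where $\chi_k=\chi_0(\cdot-k)$ is supported in $B_1(k)$.
Let $E_k$ be the energy of $u$ in $B_2(k)$ at the initial time of $J$. Then
$\sum E_k\le C$, and $\int_{B_1(k)}e(t)\le E_k$ for $t\in J$. Put
$I_k=\int_J\int\chi_kf(u)\psi_t$.

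If $E_k$ is below a small absolute constant, the Sobolev and Trudinger
inequalities on $B_1(k)$ give
\[
 \norm{f(u)}_{L^2(B_1(k))}\le\norm u_{L^{12}(B_1(k))}^3
 \norm{e^{u^2}}_{L^4(B_1(k))}\le CE_k^{3/2},
\]
so $\abs{I_k}\le CE_k\Psi$. For the other $k$ we multiply \eqref{eq:localpair}
by $\chi_k$ and integrate. This gives
$\abs{I_k}\le CE_k^{1/2}\Psi\le CE_k\Psi$. Now sum over $k$.
\end{proof}

\subsection{Emission of a free wave}
\begin{lemma}\label{lem:emit}
There is $c_0=c_0(E_0)>0$ with the following property. Let $u_n$ be solutions
for which $(0,0)$ is a concentration point and $[0,b_n]$ is quiet, where
$b_n\to\infty$. Along a subsequence there are free waves $\psi_n$, with
$\norm{\psi_n}\le1$ and with $\psi_n[0]$ supported in a fixed ball, such that:
\begin{enumerate}
\item[(a)] $\sup_n\norm{\psi_n[t]}_{\rm loc}\to0$ as $t\to\infty$;
\item[(b)] $\liminf\jap{u_n[t_n],\psi_n[t_n]}\ge c_0$, whenever $t_n\ge b_n$
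and the number of separated concentration times of $u_n$ in $[0,t_n]$ is
bounded in $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Given $t_n$ as in (b), divide $[b_n,t_n]$ into boundedly many quiet and short
intervals. Once (a) is known, \eqref{eq:pair} and Lemma \ref{lem:cross} show
that the short intervals change the scalar product by $o(1)$. So only the quiet
intervals need attention. Choose $r_n$ with
$\abs{\rho_{r_n}*u_n(0,0)}\ge\eta\ell(r_n)$. We may assume that $r_n\to r$.

\smallskip
\emph{i) The case $r=0$.} Let $\zeta$ be the fundamental solution of $1-\Delta$,
multiplied by a radial cut-off that is supported in $B_1$ and equal to $1$ near
$0$. Then $(1-\Delta)\zeta=\delta_0+\theta$ with $\theta\in C_c^\infty$, and
$\norm{\zeta*\rho_\delta}_{H^1}\le C_1\ell(\delta)$ for $0<\delta\le1$. Define
\[
 \psi_n[0]=\pm\frac1{C_1\ell(r_n)}\,(\zeta*\rho_{r_n},0).
\]
For the right choice of sign, $\jap{u_n[0],\psi_n[0]}\ge\eta/C_1-o(1)$.

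The fundamental solution of the Klein--Gordon equation equals
$(2\pi\tau)^{-1}\cos\tau$ inside the light cone, where
$\tau=(t^2-\abs x^2)^{1/2}$. For $t\ge8$ it follows that $\psi_n$ and its first
derivatives are $O(1/t)$ on $B_{t/2}$, uniformly in $n$. A unit ball that is
not contained in $B_{t/2}$ has at least $ct$ disjoint rotated copies, and
$\psi_n$ is radial. Hence $\norm{\psi_n[t]}_{\rm loc}\le Ct^{-1/2}$, which
proves (a).

The free wave $\rho_\delta*\psi_n$ has norm at most $\ell(\delta)/\ell(r_n)$.
On every quiet interval $I$, Lemma \ref{lem:quiet} therefore gives
\[
 \Bigl\lvert\int_I\int f(u_n)\del_t\psi_n\Bigr\rvert
 \le C\delta^{1/10}+C\frac{\ell(\delta)}{\ell(r_n)} .
\]
Letting $n\to\infty$ and then $\delta\to0$, we obtain (b) with the constant
$\eta/C_1$.

\smallskip
\emph{ii) The case $r>0$.} On $[0,b_n]$ the functions $f(u_n)$ are bounded in
$L^\infty_tL^2_x$ and in $L^1_tL^2_x$. By the theorems of Arzel\`a--Ascoli and
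Rellich, we may assume that $u_n[t]\rightharpoonup U[t]$ in $X$ for all
$t\ge0$, and that $u_n\to U$ almost everywhere. Then $U$ solves the equation in
distributions, and $f(U)\in L^1([0,\infty);L^2)$ by Fatou's lemma. So
$U[\cdot]$ is continuous in $X$. Thus $U$ is a solution, and it scatters to a
free wave $U_+$.

Since $\int F(U)\le\norm U_2\norm{f(U)}_2$, the integral $\int F(U)$ tends to
zero along a sequence of times. Hence $\frac12\norm{U_+}^2=E(U)$. We have
$\abs{\rho_r*U(0,0)}\ge\eta\ell(r)$, so $E(U)\ge c\eta^2$. We can therefore
choose a free wave $\psi$ of norm $1$, with data in $C_c^\infty$, such that
$\jap{U_+,\psi}\ge c'\eta$. Put $\psi_n=\psi$. Then (a) follows from the
dispersive decay of $\psi$.

For fixed $T$ we have $\jap{u_n[T],\psi[T]}\to\jap{U[T],\psi[T]}$, and the
right side tends to $\jap{U_+,\psi}$ as $T\to\infty$. By Lemma \ref{lem:quiet},
each quiet interval in $[T,\infty)$ changes the scalar product by at most
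$C\norm{\psi_t}_{L^4([T,\infty)\times\RR^2)}$. This tends to zero as
$T\to\infty$, by \eqref{eq:strkg} applied to $\psi_t$. So (b) holds with the
constant $c'\eta$.
\end{proof}

\subsection{Counting the concentration times}
\begin{prop}\label{prop:count}
A solution of energy at most $E_0$ has at most $C(E_0)$ separated concentration
times.
\end{prop}
\begin{proof}
For $E\le E_0$, let $M(E)$ be the supremum of the number of separated
concentration times over all solutions of energy at most $E$. Since
$\norm v_*\le C\norm v_{H^1}$, we have $M(E)=0$ for small $E$. It suffices to
show that $M(E)<\infty$ implies $M(E')<\infty$, where
$E'=\min\{E+c_0^2/4,E_0\}$.

Suppose instead that there are solutions $u_n$ of energy at most $E'$ with $2n$
separated concentration times. Keeping the first of these, we may assume that
each of the others is the earliest concentration time that follows its
predecessor at distance at least $1$. By Lemma \ref{lem:gap}, two consecutive
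times among the first $n$ are at least $c\log n$ apart. Call them $s_n^0$ and
$s_n^1$, and call the following ones $s_n^2,\dots,s_n^n$. After passing to a
diagonal subsequence, for each $k\ge0$ the gap $s_n^{k+1}-s_n^k$ either stays
bounded or tends to infinity. Let $\mathcal K$ be the set of those $k$ for
which it tends to infinity. Then $0\in\mathcal K$.

For $k\in\mathcal K$ let $a_n^k$ be the last concentration time in
$[s_n^k,s_n^k+1]$. For large $n$ the interval $[a_n^k,s_n^{k+1}]$ is quiet. We
apply Lemma \ref{lem:emit} after a translation, and take another diagonal
subsequence. This gives free waves $\psi_n^k$ such that, for every fixed $l>k$,
\begin{equation}\label{eq:persist}
 \liminf_{n\to\infty}\jap{u_n[s_n^l],\psi_n^k[s_n^l]}\ge c_0,\qquad
 \norm{\psi_n^k[s_n^l]}_{\rm loc}\to0 .
\end{equation}

We claim that $\mathcal K$ is finite. Let $k<k'$ belong to $\mathcal K$. At
time $a_n^{k'}$ the wave $\psi_n^{k'}$ is supported in a ball of fixed radius,
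while $\norm{\psi_n^k[a_n^{k'}]}_{\rm loc}\to0$. Hence
$\jap{\psi_n^k,\psi_n^{k'}}\to0$. Take $N$ elements of $\mathcal K$, and sum
\eqref{eq:persist} over them with $l$ larger than all of them. We obtain
$Nc_0\le(2E_0N)^{1/2}$, which proves the claim.

Let $l=1+\max\mathcal K$. The times $s_n^l,\dots,s_n^{l+M(E)}$ lie in an
interval of length at most $R$, where $R\ge1$ is independent of $n$ and may be
taken as large as we wish. Choose concentration points $(s_n^k,x_n^k)$ at these
times, and let $D_n=\bigcup_kB_{3R}(x_n^k)$. By \eqref{eq:persist}, the norm of
$\psi_n^0[s_n^l]$ on $D_n$ tends to zero. Its scalar product with $u_n[s_n^l]$
is therefore carried by the complement of $D_n$, and
\[
 \int_{\RR^2\setminus D_n}e(u_n)(s_n^l)\,dx\ge\tfrac12c_0^2-o(1).
\]
Take a Lipschitz function $\chi_n$ with values in $[0,1]$ that vanishes outside
$D_n$, equals $1$ on each $B_{2R}(x_n^k)$, and satisfies
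$\abs{\nabla\chi_n}\le1/R$. The solution $\tilde u_n$ with
$\tilde u_n[s_n^l]=\chi_nu_n[s_n^l]$ has energy at most
\[
 E'-\tfrac12c_0^2+CR^{-1}+o(1)\le E
\]
if $R$ and $n$ are large. By finite speed of propagation it agrees with $u_n$
on each of the sets $\{s_n^k\}\times B_1(x_n^k)$. So it has $M(E)+1$ separated
concentration times, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:kg}}
By Proposition \ref{prop:count}, the time axis is a union of at most $C(E_0)$
quiet or short intervals. On a short interval $J$, Sobolev's inequality gives
$\norm u_{S(J)}\le C$, and $f(u)\in C(J;L^2)$. Together with Lemma
\ref{lem:quiet} we obtain
\[
 \norm u_{S(\RR)}+\norm u_{L^4(\RR\times\RR^2)}\le C(E_0),\qquad
 f(u)\in L^1(\RR;L^2).
\]
So $u$ scatters, by Lemma \ref{lem:duhamel}.

It remains to consider the map $u[0]\mapsto v_+[0]$. Fix a free wave $v$. By
approximation with smooth data, $\norm{v(t)}_*\to0$ as $t\to\infty$. Let
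$\norm\cdot_W$ denote the left side of \eqref{eq:strkg} for $I=[T,\infty)$, and
let $\mathcal B=\{u:\norm{u-v}_W\le\delta\}$. If $\delta$ is small and then $T$
is large, every $u\in\mathcal B$ satisfies $\norm u_{S(I)}\le2\delta$ and
$\norm{u(t)}_*\le\frac1{10}$ on $I$. For $u,u'\in\mathcal B$ and
$z=\max\{\abs u,\abs{u'}\}$ we have
\[
 \norm{g(u)-g(u')}_2\le C\norm{u-u'}_{12}\norm z_{12}^{7/5}
 \norm{z^{13/5}e^{z^2}}_{10/3}.
\]
Estimating the cubic term in $L^3L^6$ as before, we find
\[
 \norm{f(u)}_{L^1L^2}\le C\delta^{12/5},\qquad
 \norm{f(u)-f(u')}_{L^1L^2}\le C\delta^{7/5}\norm{u-u'}_W ,
\]
where $C$ depends only on $\norm v$. Hence the Duhamel equation is a
contraction on $\mathcal B$, both for data prescribed at $t=T$ and for data
prescribed at $t=\infty$, provided these are within $c\delta$ of $v$. The fixed
points are Lipschitz functions of the data.

By Theorem \ref{thm:gwp} the fixed points are global solutions, so our map is
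onto. Any solution that scatters to $v$ lies in $\mathcal B$ for large $T$, by
\eqref{eq:strkg} and $f(u)\in L^1L^2$. So the map is injective, and
$u[T]\mapsto v_+[0]$ is continuous in both directions near that solution.
Finally, $u[0]\mapsto u[T]$ is a homeomorphism by Theorem \ref{thm:gwp}. \qed

\begin{thebibliography}{99}

\bibitem{Bo} J. Bourgain, \emph{Global wellposedness of defocusing critical
nonlinear Schr\"odinger equation in the radial case}, J. Amer. Math. Soc.
\textbf{12} (1999), 145--171.

\bibitem{Do} B. Dodson, \emph{Global well-posedness and scattering for the
defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d=2$}, Duke
Math. J. \textbf{165} (2016), 3435--3516.

\bibitem{Gl} R. T. Glassey, \emph{On the asymptotic behavior of nonlinear wave
equations}, Trans. Amer. Math. Soc. \textbf{182} (1973), 187--200.

\bibitem{IMM} S. Ibrahim, M. Majdoub, and N. Masmoudi, \emph{Global solutions
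for a semilinear, two-dimensional Klein--Gordon equation with exponential-type
nonlinearity}, Comm. Pure Appl. Math. \textbf{59} (2006), 1639--1658.

\bibitem{IMM2} S. Ibrahim, M. Majdoub, and N. Masmoudi, \emph{Well- and
ill-posedness issues for energy supercritical waves}, Anal. PDE \textbf{4}
(2011), 341--367.

\bibitem{IMMN} S. Ibrahim, M. Majdoub, N. Masmoudi, and K. Nakanishi,
\emph{Scattering for the two-dimensional energy-critical wave equation}, Duke
Math. J. \textbf{150} (2009), 287--329.

\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J.
Math. \textbf{120} (1998), 955--980.

\bibitem{KSV} R. Killip, B. Stovall, and M. Visan, \emph{Scattering for the
cubic Klein--Gordon equation in two space dimensions}, Trans. Amer. Math. Soc.
\textbf{364} (2012), 1571--1631.

\bibitem{LSW} L. Li, R. Shen, and L. Wei, \emph{Energy distribution of
solutions to defocusing semi-linear wave equation in two dimensional space},
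arXiv:2104.13041.

\bibitem{NO} M. Nakamura and T. Ozawa, \emph{Global solutions in the critical
Sobolev space for the wave equations with nonlinearity of exponential growth},
Math. Z. \textbf{231} (1999), 479--487.

\bibitem{Na} K. Nakanishi, \emph{Energy scattering for nonlinear Klein--Gordon
and Schr\"odinger equations in spatial dimensions 1 and 2}, J. Funct. Anal.
\textbf{169} (1999), 201--225.

\bibitem{Sa} M. Sack, \emph{Scattering for a massless critical nonlinear wave
equation in two space dimensions}, Anal. PDE \textbf{7} (2014), 701--715.

\bibitem{SS} M. Sack and M. Struwe, \emph{Scattering for a critical nonlinear
wave equation in two space dimensions}, Math. Ann. \textbf{365} (2016),
969--985.

\bibitem{ShS} J. Shatah and M. Struwe, \emph{Well-posedness in the energy space
for semilinear wave equations with critical growth}, Internat. Math. Res.
Notices (1994), no.~7, 303--309.

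\bibitem{Str} W. A. Strauss, \emph{Decay and asymptotics for $\Box u=F(u)$},
J. Funct. Anal. \textbf{2} (1968), 409--457.

\bibitem{St} M. Struwe, \emph{The critical nonlinear wave equation in two space
dimensions}, J. Eur. Math. Soc. \textbf{15} (2013), 1805--1823.

\end{thebibliography}
\end{document}
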